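# The Clifford torus minimizes area in its Hamiltonian isotopy class in $\mathbb{CP}^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Oh's volume-minimizing conjecture for the complex projective plane, including the equality case. More generally, the Legendrian lift of the Clifford torus minimizes area in its $\mathbb Z_3$-equivariant Legendrian isotopy class in $S^5$.

## 1. Introduction

Give $\mathbb{CP}^2$ the Fubini–Study metric of holomorphic sectional curvature $4$. The Clifford torus $L_0=\{|u_1|=|u_2|=|u_3|\}$ is a minimal Lagrangian surface of area $4\pi^2/(3\sqrt3)$. In 1990 Oh proved that the Clifford torus in $\mathbb{CP}^n$ is Hamiltonian stable. He conjectured that it minimizes volume in its Hamiltonian isotopy class [O1, O2]. We prove this for $n=2$.

**Theorem A.** *For every Hamiltonian diffeomorphism $\varphi$ of $\mathbb{CP}^2$,*
$$\operatorname{Area}\varphi(L_0)\ge \frac{4\pi^2}{3\sqrt3}.$$
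*Equality holds if and only if $\varphi(L_0)=gL_0$ for some $g\in U(3)$.*

Let $\Gamma\cong\mathbb Z_3$ act on $S^5\subset\mathbb C^3$ by cube roots of unity. The Legendrian torus
$$\Lambda_0=\{u\in S^5:\ |u_1|=|u_2|=|u_3|,\ u_1u_2u_3>0\}$$
is $\Gamma$-invariant and covers $L_0$ three times. Let $\mathcal C$ be the set of its images under $\Gamma$-equivariant contact isotopies of $S^5$.

**Theorem B.** *Every $\Lambda\in\mathcal C$ has area at least $4\pi^2/\sqrt3$. Equality holds if and only if $\Lambda=g\Lambda_0$ for some $g\in U(3)$.*

A Hamiltonian isotopy of $\mathbb{CP}^2$ lifts to a contact isotopy commuting with the Hopf action, and the Hopf map is locally isometric on Legendrians. So Theorem B implies Theorem A. We do not treat $\mathbb{CP}^n$ for $n\geq3$, or Oh's companion conjecture in $\mathbb C^2$.

**Previous results.** Floer theory and integral geometry give the analogous theorem for $\mathbb{RP}^n$ (Kleiner and Oh [O1]) and for the product of equators in $S^2\times S^2$ [IOS]. For $L_0$ that method gives Goldstein's bound
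$$\operatorname{Area}\varphi(L_0)\ge\frac3\pi\operatorname{Area}L_0$$
[G]. To my knowledge this was the best bound known; see [DE]. Urbano [U] showed that a smooth minimizer, if there is one, is congruent to $L_0$.

Competitors with continuous symmetry can be studied by reduction with the Hsiang–Lawson metric, as in Kajigaya [K]. The recent classification of embedded minimal Lagrangian tori [X1] and the Willmore-type inequalities [X2, X3] do not bound the area of a general competitor.

**Method.** Put
$$m=\inf_{\mathcal C}\operatorname{Area}\le4\pi^2/\sqrt3<23<8\pi .$$
We show that a well-chosen minimizing sequence converges, as varifolds, to a smooth minimal torus.

- Floer homology in characteristic $3$ gives $m>0$.
- Penalizing the logarithm of the curvature gives a minimizing sequence that satisfies a sharp Li–Yau identity at most points and *all* scales.
- Since $m<8\pi$, this excludes multiple sheets in the limit.
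- Legendrian contact homology excludes the remaining singularities, which include the Schoen–Wolfson cones.

Besides the standard foundations of geometric measure theory [S], Floer theory and Legendrian contact homology, we use two specific results.

**(U)** [U, Theorem 3.1] A Hamiltonian stable minimal Lagrangian immersion of a closed orientable surface of genus at most $4$ into $\mathbb{CP}^2$ is an embedding onto a torus congruent to $L_0$.

**(DG)** [DG] The torus $\Lambda_0$, placed in a Darboux ball, has zero Maslov class. Its Chekanov–Eliashberg algebra over $\mathbb C[H_1(\Lambda_0)]$ has a $\mathbb Z$-graded augmentation to $\mathbb C$.

## 2. A Li–Yau identity

### The sphere

Let $\langle\cdot,\cdot\rangle$ be the Hermitian product, linear in the first variable. A function $f$ on $S^5$ generates the contact vector field $f\,iu+\frac i2\nabla_Hf$. Here $\nabla_H$ denotes differentiation along the contact distribution, with the connection pulled back from $\mathbb{CP}^2$.

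A Legendrian surface $\Lambda$ has mean curvature vector $i\nabla\theta$, where $\theta$ is the locally defined Lagrangian angle of its cone. The form $d\theta/\pi$ represents the Maslov class. The first variation of area is therefore
$$\mathcal A'_\Lambda(f)=-\tfrac12\int_\Lambda\nabla\theta\cdot\nabla f .$$

The next identity is a Legendrian analogue of the Li–Yau inequality [LY]. It is a spherical form of the monotonicity formulas in [SW, R1, PR], and its test function is modelled on Rivière's.

**Lemma 2.1.** *Let $a\in\mathbb C^3$ with $|a|<1$. Put $w=\langle u,a\rangle$ and $f_a=\arg(1-w)$. For every closed Legendrian surface $\Lambda$,*
$$\int_\Lambda\Big(\frac{1-|a|^2}{|1-w|^2}+2|\nabla f_a|^2\Big)=\operatorname{Area}\Lambda-2\mathcal A'_\Lambda(f_a).$$

*Proof.* We have $\Delta w=-2w+i\nabla\theta\cdot\nabla w$. Also $|\nabla w|^2=|a|^2-|w|^2$, because $u$ and an orthonormal tangent frame form a unitary basis. With $G=\log|1-w|$ these give
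$$\Delta G=2\operatorname{Re}\frac w{1-w}-\nabla\theta\cdot\nabla f_a-|\nabla G|^2+|\nabla f_a|^2,$$
$$|\nabla G|^2+|\nabla f_a|^2=1+2\operatorname{Re}\frac w{1-w}-\frac{1-|a|^2}{|1-w|^2}.$$
Eliminate $|\nabla G|^2$ and integrate. ∎

### Heisenberg charts

Let $\mathbb H=\mathbb C^2\times\mathbb R$, with group law and contact form
$$(\zeta',\tau')(\zeta,\tau)=(\zeta'+\zeta,\ \tau'+\tau+\operatorname{Im}\langle\zeta,\zeta'\rangle),\qquad \alpha=d\tau-\operatorname{Im}\langle d\zeta,\zeta\rangle .$$
Identify the contact spaces with $\mathbb C^2$ through $d\zeta$, and measure area with $|d\zeta|^2$. Write $\zeta=x+iy$ and $z=(x\cdot y-\tau)/2$, so that $\ker\alpha=\ker(dz-y\,dx)$.

A *rescaling* is a composition of left translations, unitary rotations and dilations $(\zeta,\tau)\mapsto(s\zeta,s^2\tau)$. A *plane* is a left translate of a Lagrangian subspace $P\subset\mathbb C^2\times\{0\}$. We put $P_0=\mathbb R^2$. The *axis* is $\{\zeta=0\}$.

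For $p=(\zeta',\tau')$ and $\lambda\ge0$ define
$$W_{p,\lambda}(\zeta,\tau)=\lambda+\tfrac12|\zeta-\zeta'|^2+i\big(\tau-\tau'-\operatorname{Im}\langle\zeta,\zeta'\rangle\big),\qquad h_{p,\lambda}=\arg W_{p,\lambda}.$$
Then $d(p,q)=|2W_{p,0}(q)|^{1/2}$ is the Korányi metric. Its balls are written $B_R(p)$, and $B_R=B_R(0)$. For horizontal $v$ we have $dW_{p,\lambda}(v)=\langle v,\zeta-\zeta'\rangle$. Hence, for Lagrangian $P$,
$$\nabla^Ph_{p,0}=0\iff(\zeta-\zeta')\,W_{p,0}\in P. \tag{1}$$

Put
$$e_{p,\lambda}=\frac{2\lambda}{|W_{p,\lambda}|^2}+2|\nabla^Ph_{p,\lambda}|^2 .$$
Its integrals over Legendrians are invariant under rescaling, with $\lambda$ scaling like area. On a plane $\Pi$ we have $\Delta W=2$ and $|\nabla W|^2=2(\operatorname{Re}W-\lambda)$, so $\Delta\log|W|=e_{p,\lambda}$. Therefore
$$\int_\Pi e_{p,\lambda}=4\pi\qquad\text{for all }\Pi,\ p\text{ and }\lambda>0. \tag{2}$$

Let $\eta=\frac12|\zeta|^2+i\tau$. The Cayley map $u=(\sqrt2\zeta,1-\eta)/(1+\eta)$ identifies $\mathbb H$ with $S^5$ minus a pole, which we may move by $U(3)$. Spherical area becomes area weighted by $\varrho=2/|1+\eta|^2$.

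Let $a(p,\lambda)$ be the image of $(\zeta',\eta')$ under the same formula, where $\eta'=\lambda+\frac12|\zeta'|^2+i\tau'$. Then
$$1-\langle u,a\rangle=\frac{2W_{p,\lambda}}{(1+\eta)(1+\bar\eta')},\qquad 1-|a|^2=\frac{4\lambda}{|1+\eta'|^2}.$$
Writing $f_{p,\lambda}=f_{a(p,\lambda)}$, Lemma 2.1 becomes
$$\int_\Lambda\tilde e_{p,\lambda}=\operatorname{Area}\Lambda-2\mathcal A'_\Lambda(f_{p,\lambda}),\qquad
\tilde e_{p,\lambda}=\frac{2\lambda}{|W_{p,\lambda}|^2}+2|\nabla^P(h_{p,\lambda}-h_{0,1})|^2. \tag{3}$$
Integrals in a chart use Heisenberg area, while "Area" always means spherical area.

A *varifold* is a Radon measure $V$ on the space of pairs $(q,P)$, with $q\in\mathbb H$ and $P$ Lagrangian. Its projection to $\mathbb H$ is denoted by $\mu$, and $\operatorname{spt}V$ means $\operatorname{spt}\mu$. A *cycle* is a locally integral $2$-current $T$ with $\partial T=0$ and $T\llcorner\alpha=0$. Its tangent planes are Lagrangian, and $|T|$ is its varifold. We write $[\Sigma]$ and $|\Sigma|$ for the current and varifold of an oriented surface.

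## 3. Two consequences of Floer theory

**Proposition 3.1.** $m>0$.

*Proof.* Let $\mathbb T=\{|u_j|^2=\frac13,\ j=1,2,3\}\subset S^5$.

**Step 1.** *No $\Gamma$-invariant Hamiltonian compactly supported in $\mathbb C^3\setminus\{0\}$ displaces $\mathbb T$.*

We take the Floer complex of the monotone torus $\mathbb T\subset\mathbb C^3$ [O3, O4], with the spin structure given by its invariant framing. We divide all generators and moduli spaces by $\Gamma$.

To do so, use $\Gamma$-invariant almost complex structures $J_t$ that are standard near $0$, near infinity, and for $t=0,1$. Strips lie in $\mathbb C^3$ and may pass through $0$, so compactness and gluing are as usual. The group acts freely on Hamiltonian chords, so no nontrivial element takes a strip to a translate of itself. The usual transversality argument [FHS] therefore works with invariant data. The same holds for continuation maps and their homotopies. Thus the quotient complex is independent of the Hamiltonian up to chain homotopy, and it suffices to show that its homology over $\mathbb F_3$ is nonzero.

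The Maslov index $2$ discs through a point of $\mathbb T$ are the three coordinate discs. They are regular and count with the same sign [C]. If their boundaries are $b_1,b_2,b_3$, then $H_1(\mathbb T/\Gamma)$ has basis $b_1,\ b_2,\ (b_1+b_2+b_3)/3$. In the corresponding variables the disc potential is
$$\Phi=a_1+a_2+\frac{a_3^3}{a_1a_2}.$$

Use a small Hamiltonian extending the standard perfect Morse function on the torus $\mathbb T/\Gamma$. The complex is $C^0\oplus\dots\oplus C^3$, with ranks $1,3,3,1$. Its differential is $\partial_0+\partial_1+\partial_2$, where $\partial_j$ has degree $1-2j$ and $\partial_0$ is the Morse differential [O4].

Twist one boundary of the strips by $\mathbb Z[H_1(\mathbb T/\Gamma)]$. The differential then squares to $\pm(\Phi-3)$. For suitable generators $\gamma_0\in C^0$ and $\gamma_1,\gamma_2,\gamma_3\in C^1$ we have $\partial_0\gamma_0=\sum(a_j-1)\gamma_j$. Hence
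$$\sum_j(a_j-1)\,\partial_1\gamma_j=\pm(\Phi-3)\gamma_0 .$$
Differentiate at $a=(1,1,1)$. In the untwisted integer complex we obtain
$$\partial_0=0,\qquad \partial_1\gamma_1=\partial_1\gamma_2=0,\qquad \partial_1\gamma_3=\pm3\gamma_0.$$
The untwisted differential squares to zero, so $\partial_1C^2\subset\mathbb Z\gamma_1+\mathbb Z\gamma_2$. Modulo $3$, the element $\gamma_3$ is therefore a cycle and not a boundary.

**Step 2.** *Every $\Lambda=\phi(\Lambda_0)\in\mathcal C$ meets $\mathbb T$.*

Extend the contact isotopy to a homogeneous, $\Gamma$-equivariant Hamiltonian isotopy of $\mathbb C^3\setminus\{0\}$, ending at $\hat\phi$. If $\Lambda\cap\mathbb T=\emptyset$, the compact set $\hat\phi^{-1}(\mathbb T)$ misses the closed cone over $\Lambda_0$.

Let $r$ be a positive smooth function of period $2\pi/3$ such that $r^2$ has mean $1$. In the spirit of [Mo], put
$$\mathbb T_r=\{r(t)e^{it}u:\ t\in\mathbb R,\ u\in\Lambda_0\}.$$
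These are embedded $\Gamma$-invariant Lagrangian tori with the same Liouville class as $\mathbb T_1=\mathbb T$. Linear interpolation of $r^2$ shows that they are equivariantly Hamiltonian isotopic to $\mathbb T$ in $\mathbb C^3\setminus\{0\}$.

Choose $r$ very small outside a very small neighbourhood of $\frac{2\pi}3\mathbb Z$. Then $\mathbb T_r$ misses $\hat\phi^{-1}(\mathbb T)$. After cutting off the Hamiltonians, this contradicts Step 1.

The class $\mathcal C$ is $U(3)$-invariant, so $\Lambda$ meets $g\mathbb T$ for every $g$. The area formula gives
$$1\le\int_{U(3)}\#(\Lambda\cap g\mathbb T)\,dg\le C\operatorname{Area}\Lambda .\qquad∎$$

**Proposition 3.2.** *Let $\Lambda\subset\mathbb H$ be Legendrian isotopic to $\Lambda_0$. Let $S_t$ be a loop of parametrized standard Legendrian spheres in $\mathbb H\setminus\Lambda$ with $\operatorname{lk}(S_0,\Lambda)\ne0$. Then the loop of tangent planes at a marked point of $S_t$ has Maslov index $0$.*

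*Proof.* A generic isotopy of surfaces in $S^5$ misses the pole, so (DG) gives a graded augmentation for $\Lambda$. The standard sphere has one too. Make the link $S_0\cup\Lambda$ chord generic and choose Maslov potentials.

For each pair of graded augmentations of the components, the Reeb chords from $S_0$ to $\Lambda$ span a finite-dimensional $\mathbb Z$-graded linearized complex. Its Euler characteristic is $\pm\operatorname{lk}(S_0,\Lambda)\neq0$. Let $I\subset\mathbb Z$ be the set of degrees in which at least one of these complexes has homology. It is finite and nonempty. It is invariant under Legendrian isotopy of the graded link, by [EES] with the link grading of [Mi].

Going around the loop shifts the potential of $S_0$ by the Maslov index $n$. Thus $I=I\pm n$, and $n=0$. ∎

## 4. A good minimizing sequence

Let $K(\Lambda)=2+\max|A|$, where $A$ is the second fundamental form. Put $N_j(f)=\sup|\nabla_H^jf|$. The logarithmic penalty below plays the role of the entropy condition in Rivière's viscosity method [R2].

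**Lemma 4.1.** *There are $\Lambda_k\in\mathcal C$ with $\operatorname{Area}\Lambda_k\to m$ such that $K_k=K(\Lambda_k)$ satisfies $\log K_k=o(k)$, and*
$$|\mathcal A'_{\Lambda_k}(f)|\le\frac Ck\Big(1+N_1(f)+N_2(f)+\frac{N_3(f)}{K_k}\Big)\qquad\text{whenever }\|f\|_{C^4}\le e^k. \tag{4}$$

*Proof.* Choose $\Lambda_k$ within $\epsilon_k$ of the infimum of $\operatorname{Area}+\frac1k\log K$ on $\mathcal C$, where $\epsilon_k\to0$ is fixed below. These infima tend to $m$, which gives the first two assertions.

By averaging, we may assume that $f$ is $\Gamma$-invariant. Under its flow, the projection of the surface to $\mathbb{CP}^2$ is an immersion with the same $|A|$, moving with velocity $Y=\frac i2\nabla_Hf$. Along the surface,
$$|Y|\le N_1,\qquad|\nabla Y|\le CN_2,\qquad|\nabla^2Y|\le C(N_3+|A|N_2).$$
The usual evolution formula gives
$$|\partial_t|A||\le C(|\nabla^2Y|+|A||\nabla Y|+|Y|).$$
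So $\log K$ increases by at most $C|t|(N_1+N_2+N_3/K_k)$ in time $t$.

For $|t|\le1$, area increases by at most $t\mathcal A'_{\Lambda_k}(f)+C_kt^2$, where $C_k\geq1$ depends only on $k$. Choose $\epsilon_k=1/(k^2C_k)$. Almost minimality at the times $t=\pm1/(kC_k)$ then gives (4). ∎

Let $C_0\ge12$ be a constant, to be fixed by Lemma 4.2. Call $p$ an **$r$-good** point of a varifold $V$, where $0<r\le\infty$, if
$$12-\frac{C_0\lambda}{R^2}\le\int_{B_R(p)}e_{p,\lambda}\,dV\le24\qquad\text{whenever }0<\lambda<R^2<r^2. \tag{5}$$
The numbers are chosen so that $12<4\pi$ and $m<24<12+4\pi$.

Goodness respects rescaling and passes to limits of varifolds and points. Take $\lambda=R^2/2$ in the upper bound, and $\lambda=R^2/(2C_0)$ in the lower bound. Since $e_{p,\lambda}\le6/\lambda$, we get
$$cR^2\le\mu(B_R(p))\le24R^2\qquad(R<r). \tag{6}$$
Fatou's lemma also gives
$$\int_{B_r(p)}|\nabla^Ph_{p,0}|^2\,dV\le12. \tag{7}$$

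**Lemma 4.2.** *Fix a chart whose pole lies on no $\Lambda_k$, and a bounded open set $U\subset\mathbb H$. For suitable $C_0$ and $r>0$, the set of points of $\Lambda_k\cap U$ that are not $r$-good has area tending to $0$.*

*Proof.* Let $\mu_k$ be the area measure of $\Lambda_k$. Put
$$\rho_k=\frac{1}{\sqrt k\,K_k},\qquad\beta_k^2=\frac{\log K_k+\sqrt k}{k}\to0,\qquad b(p,\lambda)=\int_{\Lambda_k}\tilde e_{p,\lambda}-\operatorname{Area}\Lambda_k .$$

**Step 1: scales above $\rho_k$.** Let $Z_k$ be the set of $p\in\Lambda_k\cap U$ with $|b(p,\lambda)|\ge\beta_k$ for some $\lambda\in[\rho_k^2,1]$. Let $\lambda(p)$ be the largest such $\lambda$. For $p\in Z_k$,
$$\mu_k(U\cap B_R(p))\le CR^2\qquad\text{whenever }R^2\ge\lambda(p).$$
For $R<1$ this follows from $|b(p,R^2)|\le\beta_k$. For $R\ge1$ it follows from the bound on total area.

Fix $q$, and put $\sigma(p)^2=\lambda(p)+\min(1,d(p,q))^2$. Then $\sigma\ge\rho_k$ and
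$$\mu_k\{p\in Z_k:\sigma(p)\le R\}\le CR^2 .$$
Indeed, for $R<1$ this set lies in the ball of radius $3R$ about any one of its points $p$, and $\lambda(p)\le R^2$. Moreover,
$$|\nabla_H^jf_{p,\lambda(p)}(q)|\le C\sigma(p)^{-j}\qquad(j=1,2,3).$$
Near $p$ this follows from the homogeneity of $h_{p,\lambda}$. Elsewhere $1-\langle u,a\rangle$ is bounded away from $0$.

Now set
$$f=\int_{Z_k}\operatorname{sign}b(p,\lambda(p))\;f_{p,\lambda(p)}\,d\mu_k(p).$$
Summing over dyadic values of $\sigma$ gives
$$N_1(f)\le C,\qquad N_2(f)\le C\log(1/\rho_k),\qquad N_3(f)\le C/\rho_k .$$
Also $\|f\|_{C^4}\le C\rho_k^{-8}\le e^k$ for large $k$. By (3) and (4),
$$\beta_k\,\mu_k(Z_k)\le2|\mathcal A'_{\Lambda_k}(f)|\le C\beta_k^2 .$$
Thus $\mu_k(Z_k)\to0$.

**Step 2: all scales.** From now on $p\in(\Lambda_k\cap U)\setminus Z_k$, and errors $o(1)$ are uniform in $p$ and $\lambda$. For $\rho_k^2\le\lambda\le1$ we know that
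$$\int_{\Lambda_k}\tilde e_{p,\lambda}=m+o(1). \tag{8}$$
In particular $\mu_k(B_R(p))\le CR^2$ for $\rho_k\le R\le1$.

With $d=d(p,\cdot)$ we have $|\partial_\lambda\tilde e_{p,\lambda}|\le Cd^{-4}$. Also $d^{-4}\le C\varrho$ where $d\ge1$. For the same range of $R$ it follows that
$$\int_{\Lambda_k\setminus B_R(p)}|\tilde e_{p,\lambda}-\tilde e_{p,\lambda'}|\le\frac{C\lambda}{R^2}\qquad(0<\lambda'\le\lambda\le R^2). \tag{9}$$

Rescale about $p$ by the factor $1/\rho_k$. The curvature becomes $O(k^{-1/2})$, so the surfaces subconverge to a union of planes, one of which contains the origin. By (2) and (8), and since $m<8\pi$, there is only one plane, counted with multiplicity.

So, for fixed $R$ and large $k$, the set $\Lambda_k\cap B_{R\rho_k}(p)$ is a single graph over its tangent plane at $p$. In coordinates adapted to that plane, $Dy=O(K_k|x|)$ and $D\tau=O(K_k|x|^2)$. Hence $|\nabla h_{p,\lambda}|\le CK_k$ on the graph, and
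$$\int_{\Lambda_k\cap B_{R\rho_k}(p)}\tilde e_{p,\lambda}=4\pi+O(R^{-2})+o(1)\qquad(0<\lambda\le\rho_k^2).$$
Combine this with (9) and let $R\to\infty$. We find that (8) holds for all $\lambda\in(0,1]$. The area bound and (9) then hold for all $R\le1$.

**Step 3: goodness.** By (8) and (9),
$$\int_{\Lambda_k\cap B_R(p)}\tilde e_{p,\lambda}\ge\int_{\Lambda_k\cap B_R(p)}\tilde e_{p,\lambda'}-\frac{C\lambda}{R^2}-o(1).$$
Let $\lambda'\to0$ with $k$ fixed. The integral on the right has lower limit at least $4\pi$, because $\Lambda_k$ is smooth at $p$.

Finally, $\nabla h_{0,1}$ is bounded. By Cauchy–Schwarz, replacing $\tilde e$ by $e$ changes the integral over $B_R(p)$ by at most $CR$. Choose $r$ with $Cr<\frac12$. Since $4\pi-\frac12>12$ and $m+\frac12<24$, condition (5) holds for large $k$. ∎

## 5. Multiplicity one

Call a varifold and a cycle $(V,T)$ on $\mathbb H$ **admissible** on an open set $U$ if there are $r\in(0,\infty]$, a smooth weight $\varrho>0$, and surfaces $\Lambda_k\subset\mathbb H$ Legendrian isotopic to $\Lambda_0$, such that:

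- **(a)** $|\Lambda_k|\to V$ and $[\Lambda_k]\to T$ locally in $\mathbb H$;
- **(b)** for each $r'<r$, the set of points of $\Lambda_k$ that are not $r'$-good has area tending to $0$ on compact subsets of $U$;
- **(c)** no contact isotopy compactly supported in $U$ decreases the $\varrho$-weighted mass of $V$.

By (b), every point of $U\cap\operatorname{spt}V$ is $r$-good. Call the pair *entire* if $U=\mathbb H$, $r=\infty$ and $\varrho=1$.

A subsequential limit of the sequence in Lemma 4.1 is admissible on every bounded $U$ whose $\Gamma$-translates are disjoint. Property (c) holds because an isotopy supported in $U$ extends equivariantly.

A *blow-up* is a limit of rescalings of $(V,T)$ by factors tending to infinity, centred at points $p_j\in\operatorname{spt}V$ with $p_j\to p\in U$. If $p_j=p$, it is a *tangent pair*. Such limits exist along subsequences by (6). They are entire admissible pairs: (c) passes to the limit, and (a) and (b) follow by a diagonal choice of the $\Lambda_k$.

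Call a point **flat** if some tangent pair there is $(|P|,\pm[P])$. For a cycle $T$, this refers to the pair $(|T|,T)$. Identifying subspaces with their orthogonal projections, put
$$\operatorname{tilt}(p,t)=t^{-2}\int_{B_t(p)}|P-P_0|^2\,dV.$$

**Lemma 5.1.** *There is $R_0$ with the following property. Let $q$ be $\infty$-good for $V$, let $\Pi$ be a plane, and let $n\ge1$ be an integer. If $V\ge n|\Pi|$ on $B_R(q)$ for some $R>R_0\,d(q,\Pi)$, then $q\in\Pi$ and $n=1$.*

*Proof.* If $q\notin\Pi$, rescale so that $d(q,\Pi)=1$. For $\lambda\le1$ we have $e_{q,\lambda}\le Cd(q,\cdot)^{-4}$ on $\Pi$, since $\operatorname{Im}W_{q,\lambda}$ is affine there. By (2), if $R_0$ is large then $\Pi\cap B_R(q)$ contributes at least $4\pi-\frac14$ to the integral in (5). For small $\lambda$, the disjoint ball $B_1(q)$ contributes at least $12-\frac14$. The sum exceeds $24$, a contradiction.

So $q\in\Pi$. Letting $\lambda\to0$ now gives $4\pi n\le24$. ∎

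**Lemma 5.2.** *Let $T_j$ be cycles and $R_j\to\infty$. Suppose that $0$ is flat and $R_j$-good for $|T_j|$, and that $\sup_{t\le R_j}\operatorname{tilt}_j(0,t)\to0$. Then $T_j\to\pm[P_0]$ along a subsequence, and every limit of $R_j$-good points lies on $P_0$.*

*Proof.* Let $T_j^s$ be the dilate of $T_j$ by $1/s$. Take any $s_j\in(0,1]$. By (6), the pairs $(|T_j^{s_j}|,T_j^{s_j})$ subconverge to some $(V,T)$.

All planes of $V$, and all tangent planes of $T$, equal $P_0$. By the constancy theorem, $T$ is a locally finite integer combination of left cosets of $P_0$, and $V\ge|T|$. Lemma 5.1 shows that each coset that occurs has multiplicity one and contains every $\infty$-good point, including $0$. Hence $T\in\{0,\pm[P_0]\}$.

Fix a compactly supported form $\omega$ with $[P_0](\omega)=1$. It follows that, for large $j$, the continuous function $s\mapsto|T_j^s(\omega)|$ stays within $\frac14$ of $\{0,1\}$ on all of $(0,1]$. By flatness and the tilt bound, it is close to $1$ for some small $s$. It is therefore close to $1$ at $s=1$. The argument above with $s_j=1$ finishes the proof. ∎

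Arguing by contradiction and rescaling to $s=1$, we obtain the following.

**Corollary 5.3.** *There is $\delta>0$ with the following property. Let $p\neq q$ be $r$-good points of a cycle, with $p$ flat and $s=d(p,q)\le\delta r$. If $\operatorname{tilt}(p,t)\le\delta$ for all $t\le s/\delta$, then $|x(p)-x(q)|\ge0.9\,s$.*

**Proposition 5.4.** *If $(V,T)$ is admissible on $U$, then $V=|T|$ on $U$. At $\mu$-almost every point of $U$, all tangent pairs have the form $(|P|,\pm[P])$.*

*Proof.* By (6), $\mu$ is locally doubling on its support, so Lebesgue differentiation applies. By (7), at each $p\in U\cap\operatorname{spt}V$,
$$\int_{B_t(p)}|\nabla^Ph_{p,0}|^2\,dV\to0\qquad(t\to0).$$
By Egorov's theorem, almost every $p$ is a density point of a set on which this convergence is uniform. Almost every $p$ is also a Lebesgue point of the disintegration of $V$ over $\mu$.

Let $(V',T')$ be a tangent pair at such a point. Then $V'=\mu'\otimes\nu$ for a fixed probability measure $\nu$ on the Lagrangian Grassmannian. Every point of $\operatorname{spt}\mu'$ is a limit of rescaled points of the Egorov set. Therefore
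$$\nabla^Ph_{q,0}(q')=0\qquad\text{for all distinct }q,q'\in\operatorname{spt}\mu'\text{ and all }P\in\operatorname{spt}\nu .$$

**Step 1: the support lies in the axis or in a plane.** Suppose that $v=\zeta(q')-\zeta(q)\ne0$, and put $W=W_{q,0}(q')$. Applying (1) in both orders gives $vW\in P$ and $v\overline W\in P$. Since $P$ is totally real and $\operatorname{Re}W>0$, the number $W$ is real and $v\in P$. That is, $q'\in qP$.

Suppose that some $q\in\operatorname{spt}\mu'$ is off the axis. Comparing points off the axis with $0$, and points on the axis with $q$, gives $\operatorname{spt}\mu'\subset P$ for every $P\in\operatorname{spt}\nu$. By (6), the support is not contained in a horizontal line. So $\nu$ is a point mass.

**Step 2: the axis is impossible.** Suppose that $\mu'$ is supported on the axis. Let $c_s(t)$, for small $s$, be a compactly supported deformation of $c_0(t)=(0,t)$.

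The contact field of a Hamiltonian $f$ on $\mathbb H$ is $f\partial_\tau-\frac i2\nabla_Hf$. Use tubular coordinates $(t,v)\mapsto c_s(t)\cdot(v,0)$, with $v\in\mathbb C^2$. Choose a compactly supported $f_s$ that is affine in $v$ near $v=0$ and whose field along $c_s$ is $\partial_sc_s$.

The symmetric part of $\nabla_H^2f_s$ vanishes on the curve, and its antisymmetric part is a real multiple of $i$. So along the curve the isotopy acts on contact spaces by real scalars. Its area Jacobian there is its conformal factor $\alpha(c_s'(t))$. By (c),
$$\int\big(\alpha(c_s'(t))-1\big)\,d\mu'(t)\ge0 .$$

Taking $c_s=(0,t+sg(t))$, with both signs of $s$, shows that $\mu'$ is a positive multiple of $dt$. Now take $c_s=(s\gamma(t),t)$, where $\gamma$ is compactly supported and $\int\operatorname{Im}\langle\gamma',\gamma\rangle\,dt>0$. Then $\alpha(c_s')=1-s^2\operatorname{Im}\langle\gamma',\gamma\rangle$, which violates the inequality.

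**Step 3: the plane has multiplicity one.** After a rotation, $V'=\mu'\otimes\delta_{P_0}$ and $\operatorname{spt}\mu'\subset P_0$. Let $\Lambda_k$ approximate $(V',T')$ as in (a) and (b). Choose $R_k\to\infty$ so slowly that
$$\epsilon_k=\int_{\Lambda_k\cap B_{2R_k}}|P-P_0|^2\to0,$$
and that the points of $\Lambda_k\cap B_{R_k}$ which are not $6R_k$-good have area tending to $0$.

Let $G_k$ be the set of $6R_k$-good points $p\in\Lambda_k\cap B_{R_k}$ with $\operatorname{tilt}(p,t)\le\sqrt{\epsilon_k}$ for all $t\le R_k$. By the Vitali covering lemma and (6), the rest of $\Lambda_k\cap B_{R_k}$ has area at most $C\sqrt{\epsilon_k}+o(1)$.

Lemma 5.2, applied at points of $G_k$ tending to $0$, gives $T'=\pm[P_0]$. By Corollary 5.3, the projection $x$ is injective on $G_k\cap B_R$ for fixed $R$ and large $k$. Its Jacobian tends to $1$ in measure, so $\mu'$ is at most the area measure of $P_0$. Lower semicontinuity of mass gives the reverse inequality. Hence $V'=|P_0|$.

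Finally, the mass measure of $T$ is at most $\mu$. By Step 3 and lower semicontinuity, its density with respect to $\mu$ is $1$ almost everywhere in $U$. So the mass measures of $[\Lambda_k]$ in (a) converge to that of $T$ in $U$. Reshetnyak's continuity theorem gives $V=|T|$. ∎

## 6. Regularity near flat points

This section adapts Allard's excess-decay argument [A]. The linearized equation is the biharmonic equation, as in [SW].

**Proposition 6.1.** *Let $(V,T)$ be admissible on $U$, and let $p_0\in U$ be flat. Then near $p_0$ we have $V=|\Sigma|$ and $T=[\Sigma]$ for a smooth embedded Legendrian surface $\Sigma$.*

*Proof.* For $p\in\operatorname{spt}V$ in a fixed compact neighbourhood of $p_0$ in $U$, put
$$E(p,s)=s+\min_{P'}\,s^{-2}\int_{B_s(p)}|P-P'|^2\,dV .$$
We claim that there are $\epsilon,\kappa\in(0,1)$ such that
$$E(p,s)\le\epsilon\ \Longrightarrow\ E(p,\kappa s)\le\tfrac12E(p,s). \tag{10}$$

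Put $R=10R_0+20/\delta+20$ and $\kappa=\sigma/R$, with $\sigma$ small. The constants $C$ below do not depend on $\sigma$. Suppose that (10) fails at $(p_j,s_j)$, with $E_j=E(p_j,s_j)\to0$.

Rescale $B_{s_j}(p_j)$ to $B_R$, with the optimal plane becoming $P_0$. We obtain pairs $(V_j,T_j)$ with
$$\int_{B_R}|P-P_0|^2\,dV_j\le CE_j .$$
The normalized weights satisfy $\varrho_j=1+O(E_j)$ in $C^1(B_R)$. By (c), for contact fields $X$ supported in $B_R$,
$$\int(\varrho_j\operatorname{div}_PX+X\varrho_j)\,dV_j=0. \tag{11}$$

**Graphical approximation.** A subsequence converges to an entire admissible pair, all of whose planes in $B_R$ equal $P_0$. By Proposition 5.4 and the constancy theorem, it consists in $B_R$ of cosets of $P_0$, one of which passes through $0$. By Lemma 5.1, it equals $(|P_0|,\pm[P_0])$ in $B_{10}$.

Let $\Omega=\{|x|<4\}\subset\mathbb R^2$ and $Z_j=\operatorname{spt}V_j\cap B_9\cap x^{-1}(\Omega)$. By (6), $\sup_{Z_j}(|y|+|z|)\to0$. Consequently $x_\#(T_j\llcorner Z_j)=\pm[\Omega]$.

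Let $G_j$ be the set of flat points $p\in Z_j$ with $\operatorname{tilt}(p,t)\le\delta$ for all $t\le18/\delta$. The Vitali lemma gives $\mu_j(Z_j\setminus G_j)\le CE_j$. Hence also $|\Omega\setminus x(G_j)|\le CE_j$.

By Corollary 5.3, $G_j$ is a graph over $x(G_j)$, and the graph map is $(1/0.9)$-Lipschitz for $d$. Its multiplicity is one, because $\mu_j(B_t(p))\sim\pi t^2$ almost everywhere and $0.9^{-2}<2$.

Extend the graph functions to uniformly Lipschitz functions $y_j,z_j$ on $\Omega$ that tend uniformly to $0$. Then $\int_\Omega|Dy_j|^2\le CE_j$, and $Dz_j=y_j$ almost everywhere on $x(G_j)$.

**Linearization.** Choose affine functions $\ell_j\to0$ so that $y_j-D\ell_j$ and $z_j-\ell_j$ have mean zero. The error $Dz_j-y_j$ is $O(E_j^{1/2})$ in $L^2$ and $O(E_j)$ in $L^1$. By the Poincaré inequality and Rellich's theorem, along a subsequence
$$E_j^{-1/2}(z_j-\ell_j)\to F,\qquad E_j^{-1/2}(y_j-D\ell_j)\to DF,$$
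strongly in $L^2$ and weakly in $W^{1,2}$, with $\|F\|_{W^{2,2}}\le C$.

For $\psi\in C_c^\infty(\Omega)$, use the contact field $X=D\psi\cdot\partial_y+\psi\,\partial_z$ in (11). Here and below the Hamiltonian is cut off in $(y,z)$, away from $Z_j$. Since
$$\operatorname{div}_PX=\sum_{a,b}\psi_{ab}\nabla^Py_a\cdot\nabla^Px_b,$$
we get $\int_\Omega D^2\psi:Dy_j=O(E_j)$. Thus $F$ is biharmonic.

Let $Q$ be its quadratic Taylor polynomial at $0$, and put $q_j=\ell_j+E_j^{1/2}Q$. Interior estimates for $F$ give
$$\int_{Z_j\cap\{|x|<3\sigma\}}\Big(\frac{|y-Dq_j|^2}{\sigma^2}+\frac{|z-q_j|^2}{\sigma^4}\Big)d\mu_j\le(C\sigma^4+o(1))E_j. \tag{12}$$
The set $Z_j\setminus G_j$ contributes only $o(E_j)$, because the integrand tends uniformly to $0$.

**Caccioppoli inequality.** The $1$-jet graph of $q_j$ is a plane, with direction $P_j$, say. Move it to $P_0$ by a translation and a rotation tending to the identity. Call the new coordinates $(\hat x,\hat y,\hat z)$.

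Both $(\hat y,\hat z)$ and $(y-Dq_j,z-q_j)$ vanish on this plane and converge smoothly to $(y,z)$. They therefore differ by $o(1)(|y-Dq_j|+|z-q_j|)$. So (12) also holds with $\hat y,\hat z$ in the numerators.

Let $\chi(\hat x)$ be the fourth power of a standard cutoff, equal to $1$ on $|\hat x|\le\frac32\sigma$ and supported in $|\hat x|<2\sigma$. The contact field
$$X=(\chi\hat y+\hat zD\chi)\cdot\partial_{\hat y}+\chi\hat z\,\partial_{\hat z}$$
satisfies, since $|\nabla^P\hat z|\le|\hat y|$,
$$\operatorname{div}_PX=\sum_a\nabla^P\hat y_a\cdot\nabla^P(\chi\hat y_a+\hat z\chi_a)\ge\tfrac12\chi|\nabla^P\hat y|^2-C\Big(\frac{|\hat y|^2}{\sigma^2}+\frac{\hat z^2}{\sigma^4}\Big).$$
Also $X\varrho_j=o(E_j)$ on $Z_j$, and $|\nabla^P\hat y|^2=\frac12|P-P_j|^2$. So (11) and (12) give
$$\int_{B_\sigma}|P-P_j|^2\,dV_j\le(C\sigma^4+o(1))E_j .$$
Thus $E(p_j,\kappa s_j)\le(\kappa+C\sigma^2+o(1))E_j$. For small $\sigma$ this is a contradiction, and (10) is proved.

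**Conclusion.** By flatness there are arbitrarily small $s$ for which $E(p,s)$ is as small as we wish for all $p\in\operatorname{spt}V\cap B_s(p_0)$. Iterating (10) gives a uniform power decay of $E(p,t)$. By (6), the optimal planes converge to a Hölder continuous field of planes, close to a fixed plane that we take to be $P_0$.

Corollary 5.3 now applies at all flat points near $p_0$, and these are dense in the support. As in the graphical approximation, the support is a multiplicity-one Lipschitz graph over a full disc, now with Hölder tangent planes. It is thus the $1$-jet of a function $z\in C^{2,\beta}$, for some $\beta>0$, with small Hessian.

This function is a critical point of
$$\int\varrho(x,Dz,z)\sqrt{\det(I+(D^2z)^2)}\,dx .$$
The integrand is smooth, and uniformly convex in the Hessian near $0$. Difference quotients and Schauder estimates show that $z$ is smooth. ∎

## 7. Every point is flat

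**Lemma 7.1.** *Let $(V,T)$ satisfy (a). Suppose that in some open set $V=|\Sigma|$ and $T=[\Sigma]$, with $\Sigma$ a smooth Legendrian surface. Then $\Sigma$ has zero Maslov class.*

*Proof.* Let $c\subset\Sigma$ be a simple closed curve. Identify a neighbourhood of $c$ with a neighbourhood of the zero section in $J^1(\mathbb R/\mathbb Z\times(-1,1))$, so that $\operatorname{spt}V$ becomes the zero section.

For small $\epsilon$, let $S_0$ be the standard Legendrian sphere with front
$$z=\pm(\epsilon^2-|x|^2)^{3/2}-\tfrac12\epsilon^3 .$$
It misses the zero section. Its front has exactly one critical point with $z>0$, and that point is nondegenerate. Hence a small $3$-ball $D$ bounded by $S_0$ has intersection number $\pm1$ with $\Sigma$.

Translation around $\mathbb R/\mathbb Z$ gives a loop $S_t$ whose Maslov index is that of $c$. Its trace $Y$ is compact, three-dimensional, and disjoint from $\operatorname{spt}V$.

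Consider left translations by $g$ in a small neighbourhood of the identity. The area of $\Lambda_k$ near $Y$ tends to $0$. By the area formula, so does the measure of the set of $g$ for which $gY$ meets $\Lambda_k$. Moreover $[\Lambda_k]\to T$ locally in the flat norm. By slicing, the intersection numbers $\Lambda_k\cdot gD$ converge to $\pm1$ in $L^1(dg)$.

So for some $k$ and $g$, the loop $gS_t$ misses $\Lambda_k$ and links it once. Proposition 3.2 shows that $c$ has Maslov index $0$. ∎

**Proposition 7.2.** *If $(V,T)$ is admissible on $U$, then every point of $U\cap\operatorname{spt}V$ is flat.*

*Proof.* Write $W=W_{0,0}$ and $h=h_{0,0}$. By (7) and (1), every tangent pair of an admissible pair satisfies
$$\nabla^Ph=0\quad\text{and}\quad\zeta W\in P\qquad\text{almost everywhere.} \tag{13}$$
We also use that a cycle tangent almost everywhere to a smooth vector field is invariant under its flow, by Cartan's formula.

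Let $(V_1,T_1)$ be a tangent pair of $(V,T)$.

**Step 1: $V_1$ is smooth off the axis.** Let $(V_2,T_2)$ be a tangent pair of $(V_1,T_1)$ at a point off the axis. At that point $\zeta W\neq0$. By (13), after a rotation, almost every plane of $V_2=|T_2|$ contains $(1,0)$. So its support is invariant under the flow
$$(x_1,\tau)\mapsto(x_1+t,\ \tau-ty_1).$$

The pair $(V_2,T_2)$ also satisfies (13). Since its planes are Lagrangian,
$$0=\operatorname{Im}(\zeta_1W)=x_1\tau+\tfrac12y_1|\zeta|^2\qquad\text{on }\operatorname{spt}V_2 .$$
Along a flow line, the coefficient of $t^2$ in this expression is $-y_1/2$. Hence $y_1=0$, and then $\tau=0$, on the support.

There $W$ is real, so by (13) $T_2$ is also tangent to the radial field. It is therefore a sum of half-planes $\mathbb R\times\mathbb R_+v_i$, with unit vectors $v_i\in\mathbb C$. Their number, counted with multiplicity, is even because $\partial T_2=0$. Each contributes $2\pi$ to $\int e_{0,\lambda}\,dV_2\le24$, so there are exactly two.

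The $\zeta_2$-component of a contact field can be prescribed freely along their common edge. Stationarity then gives $v_1+v_2=0$. Thus $T_2$ is a multiplicity-one plane, and Proposition 6.1 applies.

**Step 2: the components.** Let $\Sigma$ be a component of $\operatorname{spt}V_1$ minus the axis. By (13), $h$ is a constant in $(-\pi/2,\pi/2)$ on $\Sigma$, and $\Sigma$ is invariant under the horizontal flow $\dot\zeta=e^{ih}\zeta$.

Its section $\{|\zeta|=1\}$ is a closed curve on which $\tau$ is constant. This is therefore a Legendrian curve $c(s)$ in $S^3$, which we parametrize by arclength. Then $\Sigma$ is parametrized by
$$\zeta=\exp(te^{ih})\,c(s).$$
Its metric is $e^{2t\cos h}(dt^2+ds^2)$, and its Lagrangian angle in $\mathbb C^2$ is
$$\theta=h+2t\sin h+\theta_c(s),\qquad\theta_c=\arg\det(c,c').$$

Stationarity says that $\theta$ is harmonic, so $\theta_c'$ is constant. Lemma 7.1 forces $\theta_c'=0$. As $c''=-c+i\theta_c'c'$, the curve $c$ is a great circle in a Lagrangian subspace.

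The area element of $\Sigma$ is $d|W|\,ds$. Consequently
$$\int_\Sigma e_{0,\lambda}\ge2\pi\int_0^\infty\frac{2\lambda\,d|W|}{(\lambda+|W|)^2}=4\pi .$$
By (5) there is at most one component. The varifold $V_1=|T_1|$ is nonzero and gives no mass to the axis. So there is exactly one component, and $V_1=|\Sigma|$.

**Step 3: no spiralling.** Test stationarity with a compactly supported Hamiltonian $f$ equal to $1$ near the origin. Its field there is a vertical translation, so
$$0=\int_\Sigma\nabla\theta\cdot\nabla f=-4\pi\sin h .$$
Thus $h=0$, and $(V_1,T_1)$ is a multiplicity-one plane. ∎

## 8. Proof of Theorem B

Pass to a subsequence of the $\Lambda_k$ from Lemma 4.1 that converges in $S^5$ as varifolds and as currents. By Propositions 6.1 and 7.2, the limit is a smooth, closed, oriented, embedded Legendrian surface $\Sigma$ with multiplicity one. It is $\Gamma$-invariant and has area $m$, so it is nonempty by Proposition 3.1.

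For every equivariant contact isotopy $\phi_t$,
$$\operatorname{Area}\phi_t(\Sigma)=\lim_k\operatorname{Area}\phi_t(\Lambda_k)\ge m=\operatorname{Area}\Sigma. \tag{14}$$

**$\Sigma$ is minimal and connected.** By (14), the $\Gamma$-invariant form $d\theta$ is coclosed. Apply Lemma 7.1 in a chart containing $\Sigma$ and all the $\Lambda_k$. The chart is contractible, so the Maslov classes computed in $\mathbb H$ and in $S^5$ agree. Thus $d\theta$ is exact, and hence zero.

Each component of $\Sigma$ is then a closed minimal surface in $S^5$, and so has area at least $4\pi$. Since $m<8\pi$, the surface $\Sigma$ is connected.

**$\Sigma$ is a torus.** Let $g$ be its genus. Choose maps $F_1,\dots,F_{2g}:\Sigma\to S^1$ representing a basis of $H^1(\Sigma;\mathbb Z)$. Extend them to smooth maps $S^5\to\mathbb C$ of modulus one on a neighbourhood $N$ of $\Sigma$. For $|c_i|<\frac12$ put $\omega_i=d\arg(F_i-c_i)$.

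We have $\operatorname{Area}(\Lambda_k\setminus N)\to0$. So the set of parameters for which some $c_i$ lies in $F_i(\Lambda_k)$ has measure tending to $0$. For $i\ne j$, the average over the parameters of $\int_{\Lambda_k\setminus N}|\omega_i\wedge\omega_j|$ also tends to $0$, because $1/|c|$ is locally integrable on $\mathbb C$.

We can therefore choose the $c_i$, depending on $k$, so that the $\omega_i$ are smooth closed forms on $\Lambda_k$ and
$$\int_{\Lambda_k}\omega_i\wedge\omega_j\longrightarrow\int_\Sigma d\arg F_i\wedge d\arg F_j .$$
The matrices on the left have rank at most $2$, and their limit has rank $2g$. Hence $g\le1$. Since $\mathbb Z_3$ cannot act freely on $S^2$, both $\Sigma$ and $\Sigma/\Gamma$ are tori.

**Conclusion.** The Hopf map gives a minimal Lagrangian immersion $\Sigma/\Gamma\to\mathbb{CP}^2$. Every smooth function on $\Sigma/\Gamma$ extends to an invariant Hamiltonian on $S^5$, so (14) shows that this immersion is Hamiltonian stable. By (U), it is an embedding onto a torus congruent to $L_0$. Therefore
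$$m=\operatorname{Area}\Sigma=3\operatorname{Area}L_0=\frac{4\pi^2}{\sqrt3}.$$

Finally, suppose that $\Lambda\in\mathcal C$ has area $m$. It has zero Maslov class and minimizes area under equivariant contact isotopies. As above, it is minimal, and by (U) it covers a unitary image of $L_0$. Connected Legendrian lifts of that torus differ by the Hopf action, so $\Lambda=g\Lambda_0$ for some $g\in U(3)$. This proves Theorem B, and with it Theorem A. ∎
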